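# The sharp exponential constant in moment comparison for low-degree polynomials on the discrete cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a polynomial of degree at most $d$ on the discrete cube, with values in any normed space. We prove that $\|f\|_q\le (2q/p-1)^{d/2}\|f\|_p$ for all $1\le p<q<\infty$. The base is optimal for every $p$ and $q$, already for real-valued $f$. In particular, the least $C$ for which $\|f\|_2\le C^d\|f\|_1$ always holds is $\sqrt3$, which answers a question of Lifshitz. We also determine the best constant in each fixed dimension up to a polynomial factor. As an application, the least possible value of $\Pr[f>\mathbb Ef]$ for nonconstant real $f$ is $e^{-d+O(d^{1/3})}$.

## 1. Introduction

Give $\{0,1\}^n$ the uniform measure, and let $X$ be a normed space, regarded as a real space. A function $f:\{0,1\}^n\to X$ has *degree at most $d$* if it is the restriction of a polynomial of total degree at most $d$ with coefficients in $X$. Write $\|f\|_p=(\mathbb E\|f\|_X^p)^{1/p}$.

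Bonami's inequality [B], [O, Theorem 9.21] states that every real-valued $g$ of degree at most $s$ satisfies
$$\|g\|_u\le (u-1)^{s/2}\|g\|_2\qquad(u\ge2).\tag{1}$$
The base here is optimal [LC]. The usual proof relies on orthogonality in $L^2$, and it does not give the optimal base for other pairs of exponents.

### Previous results

Let $C_*$ be the least constant such that $\|f\|_2\le C_*^d\|f\|_1$ for all $n,d$ and all real $f$ of degree at most $d$. Lifshitz posed the problem of determining it in 2014 [Li].

- Real hypercontractivity gives $C_*\le e$ [O, Theorem 9.22].
- Eskenazis and Ivanisvili [EI] obtained $C_*\le2.69076$ from complex hypercontractivity.
- The best previous bounds, recorded by Ivanisvili and Xie in 2026 [IX], are
$$\sqrt3\le C_*\le 2.408\ldots$$

For a general normed space and $1<p<q$, the bound of [EI] is
$$\|f\|_q\le T_d\Big(\sqrt{\tfrac{q-1}{p-1}}\Big)\|f\|_p,$$
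where $T_d$ is the Chebyshev polynomial. For $(p,q)=(2,4)$ its base is $\sqrt3+\sqrt2$.

For real $f$ and $p=2$, Kirshner and Samorodnitsky found the best constant in each dimension $n$, up to a factor polynomial in $n$. They treated $q=4$ in [KS1] and all $q>2$ in [KS2].

### New results

**Theorem 1.** *Let $1\le p<q<\infty$. For every normed space $X$ and every $f:\{0,1\}^n\to X$ of degree at most $d$,*
$$\|f\|_q\le\Big(\frac{2q}{p}-1\Big)^{d/2}\|f\|_p .$$
*There is $c_{p,q}>0$ such that, for every $d\ge1$ and all sufficiently large $n$, some nonzero real $f$ of degree at most $d$ satisfies*
$$\|f\|_q\ge c_{p,q}\,d^{-1/2}\Big(\frac{2q}{p}-1\Big)^{d/2}\|f\|_p.$$
*In particular, $C_*=\sqrt3$.*

The case $p=2$ shows that (1) holds, with the same constant, in every normed space.

The fixed-dimension version uses the function of [KS2]. For $u>2$ and $0\le\tau\le\frac12$, put
$$\psi_u(\tau)=u-1+\log_2\big((1-\delta)^u+\delta^u\big)-\tfrac u2H(\tau)-u\tau\log_2(1-2\delta).$$
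Here $H$ is the binary entropy, and $\delta\in[0,\frac12]$ is determined by
$$\tau=\Big(\frac12-\delta\Big)\frac{(1-\delta)^{u-1}-\delta^{u-1}}{(1-\delta)^u+\delta^u}.$$

**Theorem 2.** *In the setting of Theorem 1, let $u=2q/p$ and $\tau=\min\{pd/(2n),\,1/2\}$. Then*
$$\|f\|_q\le 2^{n\psi_u(\tau)/q}\|f\|_p .$$
*For all $n$ and $d$, some real symmetric $f$ attains this bound up to a factor $(n+1)^{O_{p,q}(1)}$.*

Let $\alpha_d$ be the infimum of $\Pr[f>\mathbb Ef]$ over all $n$ and all nonconstant real $f$ of degree at most $d$. The standard bound is $\alpha_d\ge\frac14e^{-2d}$ [O, Theorem 9.24]. The same argument with [IX] gives $\frac14(2.408\ldots)^{-2d}$. Austrin and Håstad [AH] used bounds of this kind to show that dense sets support *$d$-wise uniform* distributions, meaning those whose marginal on any $d$ coordinates is uniform. We find the correct exponent.

**Corollary 3.** *There is an absolute constant $C$ such that, for all $d\ge1$,*
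$$e^{-d-\frac32d^{1/3}}\le\alpha_d\le e^{-d+Cd^{1/3}}.$$
*Every subset of $\{0,1\}^n$ of density greater than $1-e^{-d-\frac32d^{1/3}}$ supports a $d$-wise uniform distribution. For large $n$, some subset of density at least $1-e^{-d+Cd^{1/3}}$ supports none.*

Theorem 1 fails for small $p$, since the indicator of a subcube of codimension $d$ has ratio $2^{d(1/p-1/q)}$. Gaussian space has no such obstruction. There, moment comparison for all exponents was known with an unspecified absolute constant in the base [CW].

**Theorem 4.** *For the standard Gaussian measure on $\mathbb R^n$, the upper bound of Theorem 1 holds for all $0<p<q<\infty$, and its base is optimal.*

We do not determine the exact constants for fixed $d$. We also do not settle the separate problem for scalar *homogeneous* polynomials, where $\|f\|_2\le e^{d/2}\|f\|_1$ is known and $2^{d/2}$ is conjectured [IT].

### Method

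We follow the strategy of [KS1]: compare an arbitrary polynomial with symmetric ones at a subexponential cost, and remove that cost by taking tensor powers. In [KS1] the comparison is an induction on the dimension that uses orthogonality. We replace it by two steps.

1. For symmetric polynomials, we show that $|P|^{p/2}$ can be replaced by a polynomial of degree at most $\frac p2\deg P$, at polynomial cost (Section 2). Applying (1) to that polynomial produces the constant $2q/p-1$.
2. We symmetrize the $m$-th tensor power of $f$ over blocks of coordinates chosen adaptively. This gives a real polynomial in fewer than $2^n$ variables, however large $m$ is (Section 4). The univariate estimate extends to such polynomials at a cost polynomial in $m$ (Section 3).

We also use Minsky–Papert symmetrization [MP], the method of types, and Smolyak's telescoping identity [Sm]. The only nonelementary input to the upper bound in Theorem 1 is (1).

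## 2. Polynomials in one variable

Throughout, $u=2q/p$ and $i=\sqrt{-1}$. Degree bounds may be real numbers. For $N\ge1$, let
$$b(w)=b_N(w)=2^{-N}\binom Nw,\qquad [P]_p=\max_{w\in\{0,\dots,N\}}|P(w)|\,b(w)^{1/p}.$$
If $|x|$ denotes Hamming weight, the function $g(x)=P(|x|)$ on $\{0,1\}^N$ has degree at most $\deg P$, and
$$[P]_p\le\|g\|_p\le(N+1)^{1/p}[P]_p.\tag{2}$$

We use two extremal quantities.

- $S_{p,q}(N,j)$ is the supremum of $[P]_q/[P]_p$ over real univariate $P$ of degree at most $j$ with $[P]_p\ne0$.
- $R(N,s)$ is the supremum of $\|g\|_u/\|g\|_2$ over nonzero real $g$ on $\{0,1\}^N$ of degree at most $s$.

Both are nondecreasing in the degree. Multiplying functions of disjoint sets of variables gives
$$R(N,s)R(N',s')\le R(N+N',s+s').\tag{3}$$

The first lemma is an instance of Koksma's discrepancy inequality.

**Lemma 5.** *Let $\sigma$ be a finitely supported signed measure on $\mathbb R$ with $|\sigma((-\infty,t])|\le1$ for all $t$. For $z,w\in[0,N]$,*
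$$\Big|\int\log\frac{|w+i-t|}{|z+i-t|}\,d\sigma(t)\Big|\le4\log(N+1).$$

*Proof.* Assume $z\ne w$, and call the integrand $\phi(t)$. It tends to $0$ at $\pm\infty$. Both moduli are at least $1$ and they differ by at most $N$, so $|\phi|\le\log(N+1)$. The derivative $\phi'$ vanishes only where $(t-z)(t-w)=1$, so it has at most two zeros. Hence $\int|\phi'|\le4\log(N+1)$. Finally,
$$\int\phi\,d\sigma=-\int\phi'(t)\,\sigma((-\infty,t])\,dt.\qquad\square$$

**Lemma 6.** *If $p\ge1$ and $\deg P\le N/p$, then for $w\in\{0,\dots,N\}$,*
$$|P(w+i)|\,b(w)^{1/p}\le16(N+1)^5[P]_p.$$

*Proof.* Let $Z=\{\lfloor pk\rfloor:k=0,1,2,\dots\}\cap[0,N]$. The numbers $\lfloor pk\rfloor$ are distinct because $p\ge1$. So for integers $0\le t\le N$,
$$|Z\cap[0,t]|=\lceil (t+1)/p\rceil.$$
Thus $|Z|>\deg P$, and Lemma 5 applies to $\sigma=\sum_{t\in Z}\delta_t-\frac1p\sum_{t=0}^N\delta_t$.

Since $\prod_{k\ge1}(1+k^{-2})=\sinh(\pi)/\pi<4$, every finite $E\subset\mathbb Z$ and every $z\in E$ satisfy
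$$\prod_{t\in E\setminus\{z\}}|z-t|\le\prod_{t\in E}|z+i-t|\le4\prod_{t\in E\setminus\{z\}}|z-t|.\tag{4}$$

Let $L_z$, for $z\in Z$, be the Lagrange basis polynomials for the nodes $Z$. Apply (4) with $E=Z$, then Lemma 5, then (4) with $E=\{0,\dots,N\}$:
$$\begin{aligned}
|L_z(w+i)|&\le4\prod_{t\in Z}\frac{|w+i-t|}{|z+i-t|}
\le4(N+1)^4\Big(\prod_{t=0}^N\frac{|w+i-t|}{|z+i-t|}\Big)^{1/p}\\
&\le16(N+1)^4\Big(\frac{w!\,(N-w)!}{z!\,(N-z)!}\Big)^{1/p}
=16(N+1)^4\Big(\frac{b(z)}{b(w)}\Big)^{1/p}.
\end{aligned}$$
Insert this into $P(w+i)=\sum_{z\in Z}P(z)L_z(w+i)$. $\square$

**Lemma 7 (fractional powers).** *Let $1\le p<q$, $\theta>0$ and $0\le j\le N/p$. Then*
$$S_{p,q}(N,j)\le16(N+1)^{5+4/\theta}\,S_{p/\theta,\,q/\theta}(N,\theta j)^{1/\theta}.$$

*Proof.* Let $P$ be real, of degree at most $j$, with $[P]_p\neq0$. Choose $r$ attaining the maximum in $[P]_q$, and normalize so that $P(r)=1$. Then $[P]_q=b(r)^{1/q}$.

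Factor $P(t)=\prod_k(1+\zeta_k(t-r))$ with $\zeta_k\in\mathbb C$, and put
$$P_0(t)=\prod_k\big(1+(\operatorname{Re}\zeta_k)(t-r)\big).$$
Then $P_0(r)=1$ and $|P_0|\le|P|$ on $\mathbb R$. The roots $a_1\le\dots\le a_l$ of $P_0$ are real, and $l\le j$. Because they are real, $|P_0(r+i)|\ge|P_0(r)|=1$.

Set $e_k=\lfloor\theta k\rfloor-\lfloor\theta(k-1)\rfloor$ and
$$Q(t)=\prod_{k=1}^l\Big(\frac{t+i-a_k}{r+i-a_k}\Big)^{e_k}.$$
This polynomial has degree $\lfloor\theta l\rfloor\le\theta j$, and $Q(r)=1$.

The partial sums of $e_k-\theta$ lie in $(-1,0]$, so Lemma 5 applies to $\sigma=\sum_k(e_k-\theta)\delta_{a_k}$. For $w\in\{0,\dots,N\}$ it gives
$$|Q(w)|\le(N+1)^4\Big|\frac{P_0(w+i)}{P_0(r+i)}\Big|^\theta\le(N+1)^4|P_0(w+i)|^\theta.$$
Replace the coefficients of $Q$ by their real parts. This preserves both the last bound and $Q(r)=1$. Applying Lemma 6 to $P_0$, and evaluating $Q$ at $r$, we get
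$$[Q]_{p/\theta}\le(N+1)^4\big(16(N+1)^5[P]_p\big)^\theta,\qquad [Q]_{q/\theta}\ge b(r)^{\theta/q}=[P]_q^\theta.$$
Divide these inequalities and raise to the power $1/\theta$. $\square$

**Proposition 8.** *For $1\le p<q$ and every $j\ge0$,*
$$S_{p,q}(N,j)\le16(N+1)^{14}R(N,pj/2)^{2/p}.$$

*Proof.* By (2), $S_{2,u}(N,s)\le(N+1)^{1/2}R(N,s)$. It therefore suffices to prove
$$S_{p,q}(N,j)\le16(N+1)^{13}S_{2,u}(N,pj/2)^{2/p}.$$
For $j\le N/p$, this follows from Lemma 7 with $\theta=p/2$.

Suppose $j>N/p$. Since $b\ge2^{-N}$, we have $S_{p,q}(N,j)^p\le2^{N(1-p/q)}$. The polynomial $\prod_{k=1}^N(t-k)$ shows that $2^{N(1-p/q)}\le S_{1,q/p}(N,N)$. Lemma 7, with exponents $(1,q/p)$ and $\theta=\frac12$, gives
$$S_{1,q/p}(N,N)\le16(N+1)^{13}S_{2,u}(N,N/2)^2.$$
Take $p$-th roots and use $N/2<pj/2$. $\square$

Our symmetrization will only move Hamming weights in one direction, so we need a one-sided estimate. For an integer $0\le r\le N$, let
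$$I(N,r)=\begin{cases}\{r,\dots,N\},&r\le N/2,\\ \{0,\dots,r\},&r>N/2.\end{cases}$$

**Lemma 9.** *Every real $P$ of degree at most $j$ satisfies*
$$|P(r)|\,b(r)^{1/q}\le S_{p,q}(N,j)\max_{w\in I(N,r)}|P(w)|\,b(w)^{1/p}.$$

*Proof.* Assume $[P]_p>0$, and let $w_0$ attain the maximum in $[P]_p$. If $w_0\in I(N,r)$, the claim follows from the definition of $S_{p,q}$. Otherwise $b(w_0)\le b(r)$, so
$$S_{p,q}(N,j)\ge\frac{[P]_q}{[P]_p}\ge b(w_0)^{1/q-1/p}\ge b(r)^{1/q-1/p}.$$
In this case the term $w=r$ already gives the claim. $\square$

## 3. Polynomials in a bounded number of variables

Let $V$ be a finite set. For each $v\in V$, fix integers $N_v\ge1$ and $0\le r_v\le N_v$. Put
$$I_v=I(N_v,r_v),\qquad I=\prod_vI_v,\qquad M=\sum_vN_v,\qquad \beta(w)=\prod_vb_{N_v}(w_v).$$

**Proposition 10.** *Let $1\le p<q$, and let $D\ge0$ be an integer. Every real polynomial $P$ on $\mathbb R^V$ of total degree at most $D$ satisfies*
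$$|P(r)|\,\beta(r)^{1/q}\le\big(32(D+1)(M+1)^{14}\big)^{|V|}\,R(M,pD/2)^{2/p}\,\max_{w\in I}|P(w)|\,\beta(w)^{1/p}.$$

*Proof.* Fix $v$ and an integer $j\ge0$. Lemma 9 bounds evaluation at $r_v$, on polynomials of degree at most $j$, by a weighted supremum norm on $I_v$. By the Hahn–Banach theorem there is $c_{v,j}:I_v\to\mathbb R$ such that
$$\sum_{t\in I_v}c_{v,j}(t)\,t^k=r_v^k\qquad(0\le k\le j)$$
and
$$\sum_{t\in I_v}|c_{v,j}(t)|\,b_{N_v}(t)^{-1/p}\le S_{p,q}(N_v,j)\,b_{N_v}(r_v)^{-1/q}.\tag{5}$$
Put $c_{v,-1}=0$ and $\Delta_{v,j}=c_{v,j}-c_{v,j-1}$. Then $\Delta_{v,j}$ satisfies (5) with an extra factor $2$.

Let $\mathcal J$ be the set of $\mathbf j\in\mathbb Z_{\ge0}^V$ with $\sum_vj_v\le D$. We claim that
$$P(r)=\sum_{\mathbf j\in\mathcal J}\ \sum_{w\in I}P(w)\prod_v\Delta_{v,j_v}(w_v).\tag{6}$$
It suffices to check this for a monomial $\prod_vw_v^{k_v}$ with $\sum_vk_v\le D$. The inner sum then factors as $\prod_v\sum_t\Delta_{v,j_v}(t)t^{k_v}$, which vanishes if $j_v>k_v$ for some $v$. The remaining indices form the box $0\le j_v\le k_v$, which lies inside $\mathcal J$. The sum over this box telescopes to
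$$\prod_v\sum_tc_{v,k_v}(t)t^{k_v}=\prod_vr_v^{k_v}.$$
This proves (6).

By (5) and (6),
$$|P(r)|\,\beta(r)^{1/q}\le\Big(\sum_{\mathbf j\in\mathcal J}\prod_v2S_{p,q}(N_v,j_v)\Big)\max_{w\in I}|P(w)|\,\beta(w)^{1/p}.$$
By Proposition 8 and (3), each product is at most $(32(M+1)^{14})^{|V|}R(M,pD/2)^{2/p}$. Finally, $|\mathcal J|\le(D+1)^{|V|}$. $\square$

## 4. Symmetrizing a tensor power

Fix $f:\{0,1\}^n\to X$ of degree at most $d$, and an integer $m\ge1$. For a matrix $y\in\{0,1\}^{m\times n}$ with rows $y^1,\dots,y^m$, put
$$G(y)=\prod_{\ell=1}^m\|f(y^\ell)\|_X .$$
Under the uniform measure, $\|G\|_t=\|f\|_t^m$ for every $t>0$.

Let $T$ be an orbit of matrices under permutations of the rows. The function $G$ is constant on $T$; call its value $G_T$. For a binary word $v$ of length at most $n$, let $N_v$ be the number of rows that begin with $v$. These counts are the same for all matrices in $T$, and they determine $T$.

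Let $V$ be the set of words $v$ of length less than $n$ with $N_v\ge1$, including the empty word. Put $r_v=N_{v1}$, where $v1$ is $v$ followed by $1$. We use the notation of Section 3 for these data. Note that $|V|<2^n$ and $M=mn$.

For $a\in T$ and $v\in V$ of length $k-1$, define the *block*
$$B_v(a)=\{(\ell,k):\text{ row }a^\ell\text{ begins with }v\}.$$
These blocks partition the $mn$ positions. The block $B_v(a)$ has size $N_v$, contains $r_v$ ones of $a$, and depends only on the first $k-1$ columns of $a$.

The matrices of $T$ are exactly those built column by column, choosing at each step $r_v$ ones in each block $B_v$ of the new column. The number of choices at each step does not depend on the earlier choices. Hence
$$2^{-mn}|T|=2^{-mn}\prod_{v\in V}\binom{N_v}{r_v}=\beta(r).\tag{7}$$

**Proposition 11.** *Let $p\ge1$. There is a real polynomial $P$ on $\mathbb R^V$, of total degree at most $dm$, such that*
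$$P(r)=G_T\qquad\text{and}\qquad|P(w)|\,\beta(w)^{1/p}\le\|f\|_p^m\quad\text{for all }w\in I.$$

*Proof.* For each $x\in\{0,1\}^n$, choose a linear functional $\xi_x$ of norm at most $1$ with $\xi_x(f(x))=\|f(x)\|_X$. For $a\in T$, put
$$F_a(y)=\prod_{\ell=1}^m\xi_{a^\ell}\big(f(y^\ell)\big).$$
This is a real polynomial in $y$ of degree at most $dm$. It satisfies $|F_a|\le G$ and $F_a(a)=G_T$.

Fix $w\in I$, and let $A$ be uniform in $T$. Form a random matrix $Y$ by modifying $A$ independently in each block $B_v(A)$, as follows.

- If $r_v\le N_v/2$, change a uniformly random set of $w_v-r_v$ zeros to ones.
- If $r_v>N_v/2$, change a uniformly random set of $r_v-w_v$ ones to zeros.

Define $P(w)=\mathbb E\,F_A(Y)$. When $w=r$ we have $Y=A$, so $P(r)=G_T$.

*Degree.* Condition on $A=a$, and consider a monomial $\prod_{e\in J}Y_e$ with $|J|\le dm$. Its expectation is a product over the blocks. Write $J_v=J\cap B_v(a)$, and let $t$ be the number of zeros of $a$ in $J_v$.

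- If $r_v\le N_v/2$, the factor for $v$ is $\binom{w_v-r_v}{t}\big/\binom{N_v-r_v}{t}$.
- If $r_v>N_v/2$, the factor is $0$ when $t>0$, and $\binom{w_v}{|J_v|}\big/\binom{r_v}{|J_v|}$ when $t=0$.

In each case the factor is a polynomial in $w_v$ of degree at most $|J_v|$. The law of $A$ does not depend on $w$. So $P$ agrees on $I$ with a polynomial of total degree at most $dm$.

*Size.* Condition on the first $k-1$ columns of both $A$ and $Y$. This fixes the blocks in column $k$. The first $k-1$ columns of $Y$ depend only on the first $k-1$ columns of $A$ and on independent randomness. So column $k$ of $A$ is still uniform among columns with $r_v$ ones in each block.

The modification rule is invariant under permutations within blocks. Therefore column $k$ of $Y$ is conditionally uniform among columns with $w_v$ ones in each block. It takes any given value with conditional probability at most
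$$\prod_{v\in V,\ |v|=k-1}\binom{N_v}{w_v}^{-1},$$
where $|v|$ is the length of $v$. By averaging, the same bound holds when we condition only on the first $k-1$ columns of $Y$. Multiplying over $k$ gives
$$\Pr[Y=y]\le\prod_{v\in V}\binom{N_v}{w_v}^{-1}=\frac{2^{-mn}}{\beta(w)}\qquad\text{for every }y.$$
Since $p\ge1$, Jensen's inequality now gives
$$|P(w)|^p\le\mathbb E\,G(Y)^p\le\beta(w)^{-1}\|f\|_p^{pm}.\qquad\square$$

### The upper bounds in Theorems 1 and 2

There are at most $(m+1)^{2^n}$ orbits, and $\|f\|_q^{qm}=\sum_TG_T^q\,2^{-mn}|T|$. By (7), some orbit satisfies
$$\|f\|_q^m\le(m+1)^{2^n}\,G_T\,\beta(r)^{1/q}.$$
Apply Proposition 10, with $D=dm$ and $M=nm$, to the polynomial of Proposition 11. This gives
$$\|f\|_q^m\le\big(32(m+1)(dm+1)(nm+1)^{14}\big)^{2^n}\,R(nm,pdm/2)^{2/p}\,\|f\|_p^m.$$
With $n$ and $d$ fixed, the first factor is a polynomial in $m$. Take $m$-th roots and let $m\to\infty$:
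$$\|f\|_q\le\|f\|_p\,\liminf_{m\to\infty}R(nm,pdm/2)^{2/(pm)}.\tag{8}$$

By (1), $R(nm,pdm/2)\le(u-1)^{pdm/4}$. So (8) gives $\|f\|_q\le(u-1)^{d/2}\|f\|_p$, which is the upper bound in Theorem 1.

For Theorem 2 we use the following facts from [KS2, Section 1, in particular Theorem 1.3 and Corollary 1.4]. Here $s$ is an integer with $1\le s\le N/2$.

**(a)** $R(N,s)^u\le2^{N\psi_u(s/N)}$.

**(b)** The Krawtchouk polynomial $K_s$, a symmetric function of degree $s$ on $\{0,1\}^N$, satisfies
$$2^{N\psi_u(s/N)}\le N\,C^us^{u/4}\,\|K_s\|_u^u/\|K_s\|_2^u$$
with an absolute constant $C$.

**(c)** The function $\psi_u$ is concave, with $\psi_u(0)=0$ and $\psi_u'(0)=\frac u2\log_2(u-1)$.

If $0<\tau<\frac12$, insert (a) into (8) with $N=nm$ and $s=\lfloor\tau nm\rfloor$. Since $\psi_u$ is continuous at $\tau$ and $2/(pu)=1/q$, this gives the stated bound. If $\tau=\frac12$, then $\psi_u(\tau)=u/2-1$, and the claim is the trivial inequality $\|f\|_q\le2^{n(1/p-1/q)}\|f\|_p$. If $\tau=0$, then $f$ is constant. $\square$

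## 5. Sharpness

### Theorem 2

Let $s=\lfloor\tau n\rfloor$. By (c),
$$n\psi_u(\tau)\le n\psi_u(s/n)+\tfrac u2\log_2(u-1).$$
If $s=0$, take $f=1$. Otherwise, (b) and (2) give
$$S_{2,u}(n,s)\ge(n+1)^{-O_{p,q}(1)}\,2^{n\psi_u(\tau)/u}.$$
Since $s\le n/2$, Lemma 7 applies with exponents $(2,u)$ and $\theta=2/p$. As $2s/p\le d$, it yields
$$S_{p,q}(n,d)\ge(n+1)^{-O_{p,q}(1)}\,2^{n\psi_u(\tau)/q}.$$
Now (2) gives the required symmetric function. $\square$

### Theorems 1 and 4

We use a dilated Hermite polynomial; related examples appear in [LC] and [IX]. Let $0<p<q$, and let $c,C>0$ denote constants depending only on $p$ and $q$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R$, and let $\mathrm{He}_d$ be its monic orthogonal polynomial of degree $d\ge1$. Put
$$f_d(x)=\mathrm{He}_d\big(\sqrt{2/p}\;x\big),\qquad h_d(y)=\frac{\mathrm{He}_d(y)e^{-y^2/4}}{\sqrt{d!}},\qquad g_d(y)=\frac{\mathrm{He}_d(y)e^{-y^2/(2u)}}{\sqrt{d!}}.$$
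A change of variables gives
$$\frac{\|f_d\|_{L^q(\gamma)}}{\|f_d\|_{L^p(\gamma)}}=c\,\frac{\|g_d\|_{L^q(\mathbb R)}}{\|h_d\|_{L^p(\mathbb R)}}.\tag{9}$$

*The denominator.* The functions $h_d$ all have the same $L^2$ norm, and they are uniformly bounded by Cramér's inequality. So $\|h_d\|_{L^p}\le C$ for $p\ge2$.

The recurrence $yh_d=\sqrt{d+1}\,h_{d+1}+\sqrt d\,h_{d-1}$ shows that $\int(1+y^2/d)^kh_d^2\,dy$ is bounded in $d$ for each fixed $k$. For $p<2$, Hölder's inequality with $k$ large then gives $\|h_d\|_{L^p}\le Cd^{1/(2p)-1/4}$.

*The numerator.* Completing the square in $\int\mathrm{He}_d(y)e^{ty-t^2/2}\,d\gamma(y)=t^d$ gives
$$\frac{t^d}{\sqrt{d!}}=\frac{e^{t^2/(2(u-1))}}{\sqrt{2\pi}}\int g_d(y)\exp\Big(-\frac{u-1}{2u}\Big(y-\frac{ut}{u-1}\Big)^2\Big)dy.$$
Take $t=\sqrt{(u-1)d}$. Hölder's inequality and Stirling's formula yield
$$\|g_d\|_{L^{\max(q,1)}}\ge c\,d^{-1/4}(u-1)^{d/2}.\tag{10}$$

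For $p\ge1$, the ratio (9) is therefore at least $c\,d^{-1/2}(u-1)^{d/2}$. On the cube, take $f_d\big((2|x|-n)/\sqrt n\big)$. By the central limit theorem and uniform integrability, its norms converge to the Gaussian norms of $f_d$. This completes the proof of Theorem 1.

For $p<1\le q$, the same estimates bound (9) below by $c\,d^{-C}(u-1)^{d/2}$. For $q<1$, apply Cauchy's estimate to the generating function $e^{zy-z^2/2}$ on the circle $|z|^2=d/(u-1)$. Since
$$\operatorname{Re}\Big(zy-\frac{z^2}2\Big)-\frac{y^2}{2u}\le\frac{(u-1)|z|^2}2,$$
we get $\|g_d\|_\infty\le Cd^{1/4}(u-1)^{d/2}$. Combine this with (10) and $\|g_d\|_{L^1}\le\|g_d\|_{L^q}^q\|g_d\|_\infty^{1-q}$. Again (9) is at least $c\,d^{-C}(u-1)^{d/2}$. So the base in Theorem 4 cannot be lowered. $\square$

## 6. Proof of Corollary 3

*Lower bound.* Let $f\neq0$ have degree at most $d$ and mean zero, and write $\Pr[f>0]=e^{-t}$. Put $y=\frac12d^{-1/3}$ and $q=1/(1-y)$. Hölder's inequality and Theorem 1 give
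$$\tfrac12\|f\|_1=\mathbb E\,f\mathbf 1_{\{f>0\}}\le e^{-ty}\|f\|_q\le e^{-ty}\Big(\frac{1+y}{1-y}\Big)^{d/2}\|f\|_1.$$
For $0<y\le\frac12$ we have $\frac12\log\frac{1+y}{1-y}\le y+\frac49y^3$. Hence
$$t\le d+\tfrac49dy^2+\frac{\log2}{y}=d+\big(\tfrac19+2\log2\big)d^{1/3}\le d+\tfrac32d^{1/3}.$$

*Upper bound.* Let $s=\lceil d/2\rceil$, and let $\lambda$ be the largest zero of $\mathrm{He}_s$. Then $\lambda=2\sqrt s-O(s^{-1/6})$ by [Sz, Theorem 6.32]. The polynomial
$$Q(x)=\frac{\mathrm{He}_s(x)^2}{x-\lambda}$$
has degree $2s-1\le d$. It has Gaussian mean zero by orthogonality, and it is positive exactly when $x>\lambda$.

Let $f_n(x)=Q\big((2|x|-n)/\sqrt n\big)$. Then $\mathbb Ef_n\to0$, and the limiting law of $f_n$ has no atoms. So both $\Pr[f_n>\mathbb Ef_n]$ and $\Pr[f_n\ge\mathbb Ef_n]$ converge to
$$\gamma((\lambda,\infty))<e^{-\lambda^2/2}\le e^{-d+Cd^{1/3}}.$$

*Supports.* A nonempty set $E$ supports a $d$-wise uniform distribution exactly when $0$ lies in the convex hull of the vectors
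$$\Big((-1)^{\sum_{j\in J}x_j}\Big)_{1\le|J|\le d},\qquad x\in E.$$
By separation, this fails exactly when some mean-zero polynomial of degree at most $d$ is strictly negative on $E$. In that case $E$ has density at most $1-\alpha_d$. In the other direction, the sets $\{f_n<\mathbb Ef_n\}$ support no such distribution. $\square$

## 7. The upper bound in Theorem 4

In Gaussian space, an adapted drift takes the place of the adaptive blocks of Section 4.

Let $f:\mathbb R^n\to X$ have degree at most $d$. We may replace $f$ by $(f,\varepsilon)\in X\oplus_\infty\mathbb R$ and let $\varepsilon\to0$ at the end. So assume that $h=\log\|f\|_X$ is bounded below. It grows at most logarithmically.

The Boué–Dupuis formula [BD], in the form [Le, Theorem 9] for functions bounded below, gives for every $t>0$
$$\log\|f\|_t=\sup_U\Big\{\mathbb E\,h(W_1+U_1)-\frac{\mathcal E(U)}{t}\Big\},\qquad \mathcal E(U)=\frac12\,\mathbb E\int_0^1|\dot U_r|^2\,dr.\tag{11}$$
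Here $W$ is a standard Brownian motion in $\mathbb R^n$. The supremum is over adapted, absolutely continuous $U$ with $U_0=0$ and $\mathcal E(U)<\infty$.

Set
$$\rho=(u-1)^{-1/2},\qquad \kappa=\frac{(1-\rho^2)^2}{1+\rho^2},\qquad \omega(z)=(1+\rho z)(z+\rho),\qquad s(z)=1-\frac{\kappa z}{\omega(z)}.$$
Write $\langle\cdot\rangle$ for the average over $|z|=1$. On this circle, $s(z)=1-\kappa|1+\rho z|^{-2}$ is real, and $\langle\log|\omega|\rangle=0$. By Parseval's identity,
$$\big\langle|1+\rho z|^{-2}\big\rangle=\frac1{1-\rho^2},\qquad\big\langle|1+\rho z|^{-4}\big\rangle=\frac{1+\rho^2}{(1-\rho^2)^3}.$$
It follows that $\langle s^2\rangle=2\rho^2/(1+\rho^2)=p/q$.

Fix $x,y\in\mathbb R^n$, and let $\xi$ be a norming functional for $f(x+y)$. The polynomial $Q(t)=\xi(f(x+ty))$ has degree at most $d$. So $\omega(z)^dQ(s(z))$ is a polynomial in $z$, and its value at $0$ is $\rho^d\|f(x+y)\|_X$. The logarithm of its modulus is subharmonic, which gives
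$$h(x+y)\le d\log(1/\rho)+\big\langle h(x+s(z)y)\big\rangle .$$

Take $x=W_1$ and $y=U_1$. For each $z$ on the circle, apply (11) with $t=p$ to the drift $s(z)U$. This gives
$$\begin{aligned}
\mathbb E\,h(W_1+U_1)&\le d\log(1/\rho)+\log\|f\|_p+\frac{\langle s^2\rangle}{p}\,\mathcal E(U)\\
&=d\log(1/\rho)+\log\|f\|_p+\frac{\mathcal E(U)}q .
\end{aligned}$$
Now (11) with $t=q$ yields $\|f\|_q\le\rho^{-d}\|f\|_p=(2q/p-1)^{d/2}\|f\|_p$. $\square$
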